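\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PSD}{\mathbb{S}_+}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMath‍Operator{\Ov}{Ov}

\title{The Limits of Semidefinite Relaxation for\\ Degree-corrected Stochastic Block Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

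\begin{document}
\maketitle

\begin{abstract}
Semidefinite relaxations of modularity recover communities under the degree-corrected stochastic block model once the signal exceeds a spectral barrier. With many communities, exhaustive search succeeds far below this barrier. We prove that no semidefinite relaxation of size $\exp(n^c)$ can cross it, whatever graph-independent variables and constraints it uses. Below the Kesten--Stigum threshold, the value of the relaxation is asymptotically the same as on a graph without communities, and some nearly optimal point is uncorrelated with the truth. In the symmetric model, the true partition is not an optimum. These results are unconditional. They allow bounded or growing degrees, heterogeneous degrees, and up to $n^c$ communities. They follow from a general theorem: over any product measure, a lower bound against low-degree polynomials implies, after a small amount of noise, a lower bound against all semidefinite programs of weakly exponential size. We also apply this theorem to a single hidden community and to random $k$-XOR.
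\end{abstract}

\section{Introduction}

Community detection asks for a partition of a network into groups of nodes with similar connection patterns. The stochastic block model (SBM) is the usual benchmark for this task. Its degree-corrected version (DCSBM) \cite{KN} gives each node its own expected degree, as real networks require.

Semidefinite programs (SDPs) are among the most reliable tools for these models. Chen, Li and Xu \cite{CLX} introduced convexified modularity maximization (CMM), and proved that it achieves approximate and perfect clustering under DCSBM. For an SBM with $n$ nodes, communities of size $\ell$ and edge probabilities $p>q$, their condition for perfect clustering is
\begin{equation}\label{eq:CLX}
p-q\ \gtrsim\ \frac{\sqrt{qn}}{\ell}+\sqrt{\frac{p\log n}{\ell}} .
\end{equation}
Exhaustive search needs only the second term \cite{CX}. The first term is the \emph{spectral barrier}, and Chen and Xu \cite{CX} conjectured that efficient algorithms cannot significantly improve on it. At bounded degree, the corresponding conjecture places the computational limit exactly at the Kesten--Stigum threshold \cite{DKMZ}. Here too, exhaustive search does better when there are many communities \cite{AS,BMNN}.

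CMM is only one convexification of modularity. One may add triangle inequalities, ascend the sum-of-squares hierarchy, or introduce auxiliary variables tailored to the model. Can any such program cross the barrier? Existing lower bounds treat particular programs, treat other classes of algorithms, or rest on unproved hypotheses. The lower bounds of \cite{LRS} apply to arbitrary SDPs, but concern specially constructed instances. We review this literature in Section~\ref{sec:related}.

In this paper, we answer the question in the negative for all relaxations of size at most $\exp(n^c)$. Section~\ref{sec:setup} defines the model and the class of programs. Section~\ref{sec:theory} states a general transfer theorem, which converts lower bounds for low-degree polynomials into lower bounds for SDPs, and draws its consequences for clustering. The main new ingredient is an approximation result. After a little noise, any bounded function with values in the $R\times R$ positive semidefinite matrices is within $\eta$ of an \emph{everywhere positive semidefinite} polynomial, whose degree is polylogarithmic in $R/\eta$.

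\section{Problem setup and relaxations}\label{sec:setup}

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\ip{\cdot}{\cdot}$ for its inner product, and $\dist$ for the associated distance. The cone of $R\times R$ positive semidefinite matrices is $\PSD^R$, and $J$ is the all-one matrix. For a matrix $X$, let $\|X\|_1=\sum_{ij}|X_{ij}|$ and $\|X\|_{\infty\to1}=\max_{x,y\in\{\pm1\}^n}x^\top Xy$. ``With high probability'' means with probability tending to one.

\subsection{The degree-corrected stochastic block model}\label{sec:model}

The parameters are degree weights $\theta\in(0,1)^n$, a positive probability vector $\pi$ on $[r]$ with $r\ge2$, and a symmetric nonnegative $r\times r$ matrix $B$ with $B\pi=\mathbf 1$. The last condition says that expected degrees do not depend on the labels. All parameters may vary with $n$.

Labels $\sigma_1,\dots,\sigma_n$ are drawn independently from $\pi$. We allow them to be conditioned on an event of probability $w>0$, for example on prescribed community sizes. Given the labels, each pair $i<j$ is joined independently with probability $\theta_i\theta_jB_{\sigma_i\sigma_j}\le1$. We denote this law by $P_1$. The \emph{null model} $P_0$ has edge probabilities $\theta_i\theta_j$ and no communities.

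Let $A$ be the adjacency matrix, $d=A\mathbf 1$ the degree vector, and $Y^*_{ij}=\ind{\sigma_i=\sigma_j}$ the true partition matrix. The number $m:=\|\theta\|_1^2$ is approximately the expected sum of the degrees. By the spectral theorem,
\begin{equation}\label{eq:spec}
B_{ab}-1=\sum_{k=1}^{r-1}\mu_k\phi_k(a)\phi_k(b),\qquad
\Pi_{ab}:=\frac{\ind{a=b}}{\pi_a}-1=\sum_{k=1}^{r-1}\phi_k(a)\phi_k(b),
\end{equation}
where $1,\phi_1,\dots,\phi_{r-1}$ is an orthonormal basis of $L^2(\pi)$. Put $\mu_*=\max_k|\mu_k|$.

\subsection{Convex relaxations}

For a nonempty compact convex set $Q\subset\R^N$, let $h_Q(y)=\max_{x\in Q}\ip yx$.

\begin{definition}
A closed convex set $Q\subset\R^N$ has \emph{size at most $R$} if $Q=\Lambda(\PSD^R\cap\cL)$ for some affine space $\cL$ of symmetric matrices and some affine map $\Lambda$.
\end{definition}

This is the usual semidefinite extension complexity. The representation need not be symmetric, well conditioned, or efficiently constructible. For a set $Q$ of symmetric $n\times n$ matrices, we consider the program
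\begin{equation}\label{eq:sdp}
v(A):=\max_{Y\in Q}\ip{W(A)}{Y},\qquad W(A):=A-\lambda dd^\top-M .
\end{equation}
Here $\lambda\ge0$, and $M$ is a symmetric matrix with entries in $[-1,1]$. The objects $Q,\lambda,M$ may depend on all parameters of the model, but not on the graph.

CMM is the case $M=0$ and $Q=\{Y\succeq0,\ 0\le Y\le J,\ Y_{ii}=1\}$, which has size $O(n^2)$. The degree-$2t$ sum-of-squares relaxation of the set of partition matrices has size at most $(nr+1)^t$.

\subsection{Low-degree polynomials and noise}

Let $(\Omega,\nu)$ be a finite product probability space with full support. The main example is the space of graphs under $P_0$. For a vector-valued function $f$, write $\|f\|_{L^p}=(\E_\nu|f|^p)^{1/p}$.

A function has \emph{degree at most $D$} if it is a sum of functions that each depend on at most $D$ coordinates. For any probability measure $P$ on $\Omega$, the \emph{low-degree advantage} \cite{HS} is
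\[
\Adv_D(P):=\sup\big\{\E_Pf:\ f:\Omega\to\R,\ \deg f\le D,\ \|f\|_{L^2}\le1\big\}.
\]

A \emph{$t$-resampling} $\omega'$ of $\omega\in\Omega$ keeps each coordinate independently with probability $e^{-t}$, and otherwise redraws it from its marginal under $\nu$. Put $T_tf(\omega)=\E[f(\omega')\mid\omega]$. Then $T_t=e^{-t\cN}$, where $\cN=\sum_i(I-\E_i)$ and $\E_i$ averages over coordinate $i$. The operator $\cN$ is self-adjoint with nonnegative integer eigenvalues. Its eigenfunctions with eigenvalue at most $D$ span the functions of degree at most $D$. Thus $T_t$ does not increase degrees. It also contracts each $L^p$, and maps functions with values in a convex set to functions with values in that set.

\section{Theoretical results}\label{sec:theory}

We first state the general theorem, and then apply it to approximate and perfect clustering.

\subsection{From polynomials to semidefinite programs}

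\begin{theorem}\label{thm:transfer}
There is an absolute constant $C_0$ with the following property. Let $Q\subset[-1,1]^N$ be nonempty and have size at most $R$. Let $\eps\in(0,1]$ and $\eta\in(0,1/2]$, and suppose that the integer $D$ satisfies
\begin{equation}\label{eq:D}
D\ \ge\ C_0\,\eps^{-4}\log^9(RN/\eta).
\end{equation}
Then for every probability measure $P$ on $\Omega$ and every $f:\Omega\to\R^N$ of degree at most $D$,
\begin{equation}\label{eq:transfer}
\E_P\dist(T_\eps f,Q)\ \le\ \Adv_{2D}(P)^{1/2}\,\big(\|\dist(f,Q)\|_{L^4}+\eta\big).
\end{equation}
\end{theorem}

The proof is in Section~\ref{sec:pf1}. To interpret the theorem, consider a test that computes polynomial features $f$ of the data and checks by an SDP whether they lie in $Q$. If the test accepts the null model with sufficiently high probability, it must nearly accept the slightly damped features under any $P$ of small advantage. No other property of $P$ is used, and the bound does not depend on the number of coordinates of $\Omega$. Duality gives a version for optimal values.

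\begin{corollary}\label{cor:value}
In the setting of Theorem~\ref{thm:transfer}, suppose that $f$ takes values in $[-1,1]^N$ and that $\nu\{h_Q(f)>t\}\le\eta^4$. Then
\[
\E_P\big(h_Q(T_\eps f)-t\big)_+\le3N\eta\,\Adv_{2D}(P)^{1/2}.
\]
\end{corollary}

Random constraint satisfaction gives a quick illustration. For $e\in[n]^k$, write $x^e=x_{e_1}\cdots x_{e_k}$. In random $k$-XOR with $m$ expected equations, the coefficients $A_e$ are independent. Each is a uniform sign with probability $m/n^k$, and is zero otherwise.

\begin{corollary}\label{cor:xor}
Fix $k\ge3$ and $\gamma>0$, and let $n\le m\le n^{k/2-\gamma}$. Suppose that $Q\subset[-1,1]^{[n]^k}$ contains $(x^e)_e$ for every $x\in\{\pm1\}^n$ and has size at most $\exp(n^{\gamma/(5k)})$. Then $h_Q(A)\ge(1-o(1))m$ with high probability.
\end{corollary}

The true optimum $\max_x\sum_eA_ex^e$ is $O(\sqrt{mn})$ with high probability. For $m\gg n$, every such relaxation therefore reports that almost all equations can be satisfied, although only about half can.

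\subsection{The Kesten--Stigum condition}

Define the signal-to-noise ratio of the DCSBM by
\[
\kappa:=\frac{\mu_*^2\,|\theta|^2}{1-\theta_{\max}^2}.
\]
For a sparse SBM with average degree $\bar d$, we have $\kappa\sim\bar d\mu_*^2$, so $\kappa=1$ is the Kesten--Stigum threshold. For the sparse DCSBM with two symmetric communities, it is the threshold of \cite{GLM}.

Fix constants $\gamma,\delta\in(0,1/2]$ and put $c=\gamma/100$. We assume that
\begin{equation}\label{eq:KS}
\kappa\le1-\delta,
\end{equation}
together with the regularity conditions
\begin{equation}\label{eq:reg}
m\ge n,\qquad\theta_{\max}\le n^{-\gamma}|\theta|,\qquad\pi_{\min}\ge n^{-c},\qquad w\ge e^{-n^{2c}},\qquad\lambda\le\frac1{\delta m}.
\end{equation}
The first condition says that the average degree is at least about one, and the second that no single hub dominates. Nothing is required of $\theta_{\min}$. For the SBM one may take $\gamma=1/2$. Implicit constants below may depend on $\gamma$ and $\delta$.

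\subsection{Theory of approximate clustering}

The noise contributes at most order $\sqrt{nm}$ to the objective of CMM \cite{CLX}, and we measure objective values on this scale. We measure agreement with the truth by the degree-weighted overlap
\[
\Ov(Y):=\frac1m\sum_{i,j}\theta_i\theta_j\,\Pi_{\sigma_i\sigma_j}Y_{ij}.
\]
By \eqref{eq:spec}, it is nonnegative when $Y\succeq0$. For the true partition it is close to $1-\sum_a\pi_a^2$.

\begin{theorem}\label{thm:approx}
Assume \eqref{eq:KS} and \eqref{eq:reg}. Let $Q$ be any nonempty subset of $\{Y\succeq0:\ Y_{ii}\le1\ \forall i\}$ of size at most $\exp(n^c)$, and let $v_0=\E_{P_0}v(A)$.
\begin{enumerate}
\item[(a)] Under both $P_0$ and $P_1$, with probability $1-O(n^{-c})$,
\[
|v(A)-v_0|\le n^{-c}\sqrt{nm}.
\]
\item[(b)] Under $P_1$, with probability $1-O(n^{-c})$, there is $Y\in Q$ such that
\[
\ip{W(A)}{Y}\ge v(A)-n^{-c}\sqrt{nm}\qquad\text{and}\qquad\Ov(Y)\le n^{-\gamma/2}.
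\]
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:pf2}. Part (a) says that the communities have no effect on the normalized value. Part (b) excludes any recovery guarantee that applies to all nearly optimal points, as the arguments of \cite{GV,CLX} do. The theorem includes the sum-of-squares hierarchy up to degree of order $n^c/\log n$.

The constant in \eqref{eq:KS} cannot be improved. For two symmetric communities of sufficiently large constant degree, the value of the basic SDP separates $P_0$ from $P_1$ on the scale $\sqrt{nm}$ when $\kappa\ge1+\delta$ \cite{MS}.

\subsection{Theory of perfect clustering}

We next consider the symmetric model, in which $\pi$ is uniform and
\begin{equation}\label{eq:sym}
B_{ab}=1+\mu\,(r\ind{a=b}-1),\qquad\mu\ge0 .
\end{equation}

\begin{theorem}\label{thm:exact}
In the symmetric model, assume \eqref{eq:KS} and \eqref{eq:reg}. Assume also that $\theta_{\max}^2\le1-\delta$ and $n|\theta|^2\le m/\delta$. Let $Q$ have size at most $\exp(n^c)$ and contain every possible value of $Y^*$. Then with probability $1-O(n^{-c})$, there is $Y\in Q$ with
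\[
\ip{W(A)}{Y}\ \ge\ \ip{W(A)}{Y^*}+\frac{\delta^2}{10}\sqrt{nm}.
\]
In particular, $Y^*$ is not a solution of \eqref{eq:sdp}.
\end{theorem}

The assumption $n|\theta|^2\le m/\delta$ bounds the second moment of the normalized degree weights. To compare with \eqref{eq:CLX}, take an SBM with $r$ communities of size $\ell=n/r$ and mean edge probability $\bar p$. Condition \eqref{eq:KS} then reads
\[
p-q\le\frac{\sqrt{(1-\delta)\,n\bar p(1-\bar p)}}{\ell}.
\]
When $p\asymp q$ and $\log n\le r\le n^c$, this matches \eqref{eq:CLX} up to a constant. In that range, \emph{CMM is optimal up to a constant factor among all relaxations of size $\exp(n^c)$}. Exhaustive search needs a gap $p-q$ that is smaller by a factor of order $\sqrt{r/\log n}$ \cite{CX}.

For a single hidden community, we can treat much smaller communities. Let $S$ be a uniformly random $K$-subset of $[n]$. Join pairs inside $S$ with probability $p$, and all other pairs with probability $q<p$.

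\begin{theorem}\label{thm:hidden}
Suppose that $n^{1/2+\gamma}\le K\le n^{1-\gamma}$, that $n^{\gamma-1}\le q\le1/2$, and that
\[
K^2(p-q)^2\le(1-\delta)\,nq(1-q).
\]
Let $Q$ have size at most $\exp(n^c)$ and contain $\mathbf 1_U\mathbf 1_U^\top$ for every $K$-subset $U$. Then with high probability, $\mathbf 1_S\mathbf 1_S^\top$ does not maximize $\ip AY$ over $Q$.
\end{theorem}

In this range of $K$ and $q$, the theorem proves the single-community conjecture of \cite{CX} for the class of semidefinite relaxations. It covers polynomially sparse graphs as well as dense ones.

\section{Related work}\label{sec:related}

Guarantees for SDPs in block models are proved in \cite{GV,MS,CLX,FC,GFL}, among many other papers. Failure below the spectral barrier is known for specific programs. These include the convexified likelihood \cite{CX}, the standard SDP for a hidden community \cite{HWX}, and constant levels of the local statistics hierarchy \cite{BMR}.

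Low-degree lower bounds for block models were introduced by Hopkins and Steurer \cite{HS} and extended in \cite{BBKMW,SW,CMSW}. The papers \cite{DHSS,Li} derive hardness of recovery for general algorithms from versions of the low-degree conjecture. That conjecture is false in some formulations \cite{BHJK}. Bresler and Jiang \cite{BJ} obtain part of the hard regime for one community from a variant of the planted clique conjecture. Our results assume no conjecture. We borrow two devices from this line of work: the comparison with an exponential series in Lemma~\ref{lem:adv} comes from \cite{BBKMW}, and the use of held-out observations to test an estimator comes from \cite{DHSS,Li}.

Pseudocalibration \cite{BHKKMP} suggests that low-degree lower bounds should imply sum-of-squares lower bounds, but positivity has usually been verified separately for each problem. Hopkins et al.\ \cite{HKPRSS} conjectured a general implication of this type. They proved that, for robust problems, sum of squares is no stronger than spectral methods with low-degree entries. Theorem~\ref{thm:transfer} gives an implication from scalar polynomials to arbitrary SDPs, provided the data do not multiply the variables in the constraints.

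Lee, Raghavendra and Steurer \cite{LRS} proved superpolynomial size lower bounds for SDPs that approximate constraint satisfaction problems in the worst case. For linear programs, weakly exponential bounds are proved in \cite{KMR}, and random instances are studied in \cite{BR}. The idea of approximating a semidefinite factor by the square of a low-degree polynomial is due to \cite{LRS}. Their approximation is against a test functional, and its degree grows polynomially in the inverse error. We need approximation in norm, with degree polylogarithmic in the inverse error. We know of no earlier lower bound against general SDPs for random block models.

We also use the factorization theorem of \cite{GPT} and a rescaling in the spirit of \cite{BDP}. Lemma~\ref{lem:Lp} is a form of the heat-smoothing estimates in \cite{MN,EI}.

\section{Discussion and future work}

We have shown that strengthening the constraints of a convexified modularity program cannot take it below the Kesten--Stigum threshold, unless the program becomes weakly exponentially large. The model enters the argument only through a low-degree calculation and standard concentration bounds.

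The results have several limits. The exponent $c$ is small, and we have not tried to optimize it. Theorem~\ref{thm:exact} covers $r\le n^c$, whereas the barrier is expected to persist up to $r\approx\sqrt n$ \cite{CMSW}. It also does not identify the best constant for perfect clustering. Theorem~\ref{thm:approx}(b) concerns nearly optimal points and does not describe every exact optimizer. Finally, the clustering theorems require a feasible set that does not depend on the graph. Extending them to graph-dependent constraints, such as those of \cite{BMR}, is a natural next step.

\section{Proofs}

\subsection{Positive polynomial approximation}

Truncating the polynomial expansion of a positive semidefinite function can destroy its positivity. We avoid this by repeatedly subtracting squares of smooth functions, in such a way that the remainder stays positive semidefinite and its mass halves. Expectations in this subsection are under $\nu$.

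\begin{lemma}\label{lem:ent}
Let $G:\Omega\to\PSD^R$ satisfy $\Tr G\le1$ pointwise, and let $z=\E\Tr G>0$. For every $a>0$ there is $u\in(0,a)$ such that $\Phi=(T_uG)^{1/2}$ satisfies
\[
\E\ip{\Phi}{\cN\Phi}\le\frac{z\log(R/z)}{4a}.
\]
\end{lemma}

\begin{proof}
Put $G_u=T_uG$ and $H(u)=\E\Tr(G_u\log G_u)$. The eigenvalues of $G_u$ lie in $[0,1]$ and have overall mean $z/R$. By convexity of $x\log x$,
\[
-z\log(R/z)\le H(u)\le0 .
\]
For $u>0$, every $G_u(\omega)$ has the same range as $\E G$, and we take logarithms on that range. Let $\omega^i$ be $\omega$ with coordinate $i$ redrawn. Then
\[
-H'(u)=\E\ip{\cN G_u}{\log G_u}
=\frac12\sum_i\E\big\langle G_u(\omega)-G_u(\omega^i),\ \log G_u(\omega)-\log G_u(\omega^i)\big\rangle .
\]
If $X,Y$ are positive definite with orthonormal eigenpairs $(x_j,e_j)$ and $(y_k,e'_k)$, then
\[
\ip{X-Y}{\log X-\log Y}=\sum_{j,k}\ip{e_j}{e'_k}^2(x_j-y_k)(\log x_j-\log y_k)\ge4\,|X^{1/2}-Y^{1/2}|^2 .
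\]
Here we used the scalar inequality $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$. Hence
$-H'(u)\ge4\E\ip{G_u^{1/2}}{\cN G_u^{1/2}}$. The mean value theorem on $[0,a]$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:Lp}
Let $f:\Omega\to[-1,1]$, let $s\in(0,1]$, and let $D\ge1$ be an integer. There is a function $g$ of degree at most $D$ with
$\|T_sf-g\|_{L^8}\le\exp(-D(s/10)^4)$.
\end{lemma}

\begin{proof}
By duality, it suffices to bound $|\E[\psi\,T_sf]|$ for every $\psi$ with $\|\psi\|_{L^{8/7}}\le1$ that is orthogonal to all functions of degree at most $D$. For complex $z$, the function
\[
\varphi(z)=\E[\psi\,e^{-z\cN}f]=\sum_{j>D}a_je^{-jz}
\]
is a polynomial in $e^{-z}$. By Lemma~\ref{lem:stein}, $|\varphi|\le1$ on the sector $|\arg z|\le\pi/8$.

Since $\varphi$ has period $2\pi i$ and $8\tan(\pi/8)>\pi$, the same bound holds whenever $\operatorname{Re}z\ge8$. The Schwarz lemma in the variable $e^{-z}$ improves it there to $|\varphi(z)|\le e^{-D(\operatorname{Re}z-8)}$. As $10\cos(\pi/8)>9$, we get $|\varphi|\le e^{-D}$ on the arc $|z|=10$ of the sector.

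The function $\varphi(z)\exp(D(z/10)^4)$ therefore has modulus at most one on this arc. The same holds on the two bounding rays, where $z^4$ is purely imaginary. The maximum principle at $z=s$ gives the claim.
\end{proof}

\begin{proposition}\label{prop:pos}
Let $F:\Omega\to\PSD^R$ satisfy $\Tr F\le1$ pointwise. For $\eps\in(0,1]$ and $\eta\in(0,1/2]$, there is a function $S:\Omega\to\PSD^R$ with
\[
\|T_\eps F-S\|_{L^4}\le\eta\qquad\text{and}\qquad\deg S\le C\eps^{-4}\log^9(R/\eta),
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Set
\[
k=\lceil4\log_2(2/\eta)\rceil,\qquad a=\frac{\eps}{2k},\qquad L=\log(2^kR),\qquad s=\frac aL\le a .
\]
\emph{Step 1: subtracting one square.} Let $G:\Omega\to\PSD^R$ satisfy $\Tr G\le1$ and $z:=\E\Tr G\le2^{-j}$, where $0\le j<k$. We claim that
\begin{equation}\label{eq:peel}
T_{2a}G=T_t\big[(T_s\Phi)^2\big]+G'
\end{equation}
for some $t\ge0$, some symmetric-matrix-valued $\Phi$ with $|\Phi|\le1$, and some $G':\Omega\to\PSD^R$ with $\Tr G'\le1$ and $\E\Tr G'\le2^{-j-1}$.

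If $z\le2^{-k}$, take $\Phi=0$. Otherwise take $u$ and $\Phi$ from Lemma~\ref{lem:ent}, so that $\Phi^2=T_uG$. Put $t=2a-u-s$ and
\[
G'=T_t\big[T_s(\Phi^2)-(T_s\Phi)^2\big].
\]
Then \eqref{eq:peel} holds. The expression in brackets is the conditional variance of a symmetric random matrix. Thus $0\preceq G'\preceq T_{2a}G$. Since $1-e^{-x}\le x$ and $\log(R/z)\le L$,
\[
\E\Tr G'=\E\ip{\Phi}{(I-T_{2s})\Phi}\le2s\,\E\ip{\Phi}{\cN\Phi}\le2s\,\frac{zL}{4a}=\frac z2 .
\]

\emph{Step 2: iteration.} Apply Step 1 to $F$, then to the remainder, and so on, $k$ times in all. This gives
\[
T_\eps F=\sum_{j=1}^kT_{t_j}\big[(T_s\Phi_j)^2\big]+G_k,\qquad t_j\ge0 .
\]
Here $|G_k|\le\Tr G_k\le1$ and $\E\Tr G_k\le2^{-k}$. Hence $\|G_k\|_{L^4}\le2^{-k/4}\le\eta/2$.

\emph{Step 3: approximation inside the squares.} Apply Lemma~\ref{lem:Lp} to each entry of $\Phi_j$ on or above the diagonal. We obtain symmetric-matrix-valued functions $\Psi_j$ with
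\[
\|\Psi_j-T_s\Phi_j\|_{L^8}\le\frac{\eta}{6k},\qquad\deg\Psi_j\le\big\lceil(10/s)^4\log(6kR^2/\eta)\big\rceil .
\]
Since $|T_s\Phi_j|\le1$, H\"older's inequality gives $\|\Psi_j^2-(T_s\Phi_j)^2\|_{L^4}\le\eta/(2k)$. The function $S=\sum_jT_{t_j}[\Psi_j^2]$ is positive semidefinite at every point and is within $\eta$ of $T_\eps F$ in $L^4$. The degree bound follows from $1/s=O(\eps^{-1}\log^2(R/\eta))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer} and Corollary~\ref{cor:value}}\label{sec:pf1}

Write $Q=\Lambda(\PSD^R\cap\cL)$. Restricting to the range of a feasible matrix of maximal rank, we may assume that $\cL$ contains a positive definite matrix $X_0$. (If that rank is zero, $Q$ is a point, and we use a representation of size one.) Let $Y(\omega)$ be the point of $Q$ nearest to $f(\omega)$.

\paragraph{Step 1: a bounded factorization.}
Choose $X(\omega)\in\PSD^R\cap\cL$ with $\Lambda(X(\omega))=Y(\omega)$, and put $F(\omega)=X(\omega)\oplus1$. By Lemma~\ref{lem:dual}, for each unit vector $y\in\R^N$ there is $H_y\in\PSD^{R+1}$ such that $h_Q(y)-\ip y{\Lambda(X)}=\ip{H_y}{X\oplus1}$ on $\cL$. In particular,
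\begin{equation}\label{eq:fact}
h_Q(y)-\ip y{Y(\omega)}=\ip{H_y}{F(\omega)} .
\end{equation}
Let $\bar F$ maximize the determinant over the convex hull of $X_0\oplus1$ and the matrices $F(\omega)$. First-order optimality gives $\Tr(\bar F^{-1}F(\omega))\le R+1$. Also $\ip{H_y}{\bar F}\le2\sqrt N$, since $Q$ has diameter at most $2\sqrt N$. Replace
\[
F\ \text{ by }\ \frac{\bar F^{-1/2}F\bar F^{-1/2}}{R+1},\qquad H_y\ \text{ by }\ (R+1)\bar F^{1/2}H_y\bar F^{1/2}.
\]
Then \eqref{eq:fact} still holds, and now $\Tr F\le1$ and $|H_y|\le\Tr H_y\le4R\sqrt N$.

\paragraph{Step 2: approximation under $\nu$.}
Let $\mathcal A$ be the affine space of pairs $(x,Z)$ such that $h_Q(y)-\ip yx=\ip{H_y}{Z}$ for all unit $y$. Averaging \eqref{eq:fact} shows that $(T_\eps Y,T_\eps F)$ takes values in $\mathcal A$.

Put $\eta'=\eta/(11R\sqrt N)$. If $C_0$ is large enough, Lemma~\ref{lem:Lp} and Proposition~\ref{prop:pos} give functions $\widetilde Y$ and $S$ of degree at most $D$ such that
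\[
\|\widetilde Y-T_\eps Y\|_{L^4}\le\eta',\qquad\|S-T_\eps F\|_{L^4}\le\eta',\qquad S\succeq0\ \text{ everywhere}.
\]
Let $g$ be the difference between $(\widetilde Y,S)$ and its orthogonal projection onto $\mathcal A$. Then $\deg g\le D$ and $\|g\|_{L^4}\le2\eta'$. Since $\ip{H_y}{S}\ge0$, at \emph{every} point of $\Omega$ and for every unit $y$ we have
\[
\ip y{\widetilde Y}-h_Q(y)\le\ip y{\widetilde Y}-h_Q(y)+\ip{H_y}{S}\le5R\sqrt N\,|g| .
\]
It follows that, pointwise,
\begin{equation}\label{eq:point}
\dist(T_\eps f,Q)\le|T_\eps f-\widetilde Y|+5R\sqrt N\,|g| .
\end{equation}

\paragraph{Step 3: passing to $P$.}
If a vector-valued function $\psi$ has degree at most $D$, then $|\psi|^2$ has degree at most $2D$. Hence
\[
\E_P|\psi|\le(\E_P|\psi|^2)^{1/2}\le\Adv_{2D}(P)^{1/2}\|\psi\|_{L^4}.
\]
Apply this to both terms of \eqref{eq:point}, and use
$\|T_\eps f-\widetilde Y\|_{L^4}\le\|\dist(f,Q)\|_{L^4}+\eta'$.
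This proves \eqref{eq:transfer}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:value}]
Let $Q'=\{y\in[-1,1]^N:h_Q(y)\le t\}$. This set is compact, and it is nonempty by hypothesis. By Lemma~\ref{lem:dual}, $h_Q(y)\le t$ if and only if there are $H\succeq0$ and $u\ge0$ with
\[
t-\ip y{\Lambda(X)}=\ip HX+u\qquad\text{for all }X\in\cL .
\]
These equations are affine in $(y,H,u)$. The matrices $H\oplus u\oplus\diag(\mathbf 1+y)\oplus\diag(\mathbf 1-y)$ therefore show that $Q'$ has size at most $R+1+2N$. After enlarging $C_0$, Theorem~\ref{thm:transfer} applies to $Q'$. To conclude, note that $\|\dist(f,Q')\|_{L^4}\le2\sqrt N\eta$ and that $h_Q$ is $\sqrt N$-Lipschitz.
\end{proof}

\subsection{Bounds on the advantage, and proof of Corollary~\ref{cor:xor}}

Suppose that under $P$ the coordinates are independent given a latent variable, with likelihood ratios $1+\Delta_e\chi_e(\omega_e)$. Here $\Delta$ depends on the latent variable, and each $\chi_e$ has mean zero and variance one under $\nu$. Orthonormality of the products of the $\chi_e$ gives
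\begin{equation}\label{eq:series}
\Adv_D(P)^2=\sum_{|U|\le D}\Big(\E\prod_{e\in U}\Delta_e\Big)^2
\le\sum_{|\alpha|\le D}\frac{(\E\Delta^\alpha)^2}{\alpha!}
=\sum_{j=0}^D\frac{\E\ip{\Delta}{\Delta'}^j}{j!},
\end{equation}
where $\alpha$ ranges over multi-indices and $\Delta'$ is an independent copy of $\Delta$. The middle expression can only increase if we append coordinates to $\Delta$, or multiply coordinates by deterministic factors larger than one.

\begin{proof}[Proof of Corollary~\ref{cor:xor}]
Under $P$, draw $x$ uniformly and set each nonzero $A_e$ equal to $x^e$. Then $\Delta_e=(m/n^k)^{1/2}x^e$ and $\ip\Delta{\Delta'}=mn^{-k}\ip x{x'}^k$. Take $D=\lfloor n^{2\gamma/k}/(2k)\rfloor$. Since $\E|\ip x{x'}|^{kj}\le(kjn)^{kj/2}$, \eqref{eq:series} gives $\Adv_{2D}(P)^2\le e$.

Let $v_0=\E_\nu h_Q(A)$. By Lemma~\ref{lem:conc}(i), $|h_Q(A)-v_0|\le m^{2/3}$ outside an event of $\nu$-probability $\exp(-\Omega(m^{1/3}))$. Apply Corollary~\ref{cor:value} with $f=A$, $t=v_0+m^{2/3}$, $\eps=1/\log n$ and $\eta=n^{-2k}$. Condition \eqref{eq:D} holds for large $n$. Since $T_\eps A=e^{-\eps}A$ and $\E_Ph_Q(A)\ge m$, we obtain $e^{-\eps}m\le v_0+m^{2/3}+o(1)$.
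\end{proof}

To control overlaps under DCSBM, we add auxiliary observations. Let
\[
\beta=\frac{\theta_{\max}}{\pi_{\min}|\theta|},
\]
and let $\zeta\ge0$ satisfy $\zeta\beta\le1$. Under $P_1^+$, we observe $A\sim P_1$ together with signs $\xi_{ij}$ for $i<j$. Given $\sigma$, these signs are independent of each other and of $A$, with
\[
\E[\xi_{ij}\mid\sigma]=\zeta\sqrt{\theta_i\theta_j}\,\Pi_{\sigma_i\sigma_j}/|\theta| .
\]
The reference measure $P_0^+$ is the product of $P_0$ and uniform signs. Clearly $\Adv_D(P_1)\le\Adv_D(P_1^+)$.

\begin{lemma}\label{lem:adv}
Let $D\ge1$ and $\delta\in(0,1)$. If $\kappa+\zeta^2\le1-\delta$ and $\beta\sqrt{2D}\le\delta/2$, then
\[
\Adv_D(P_1^+)^2\le3\sqrt D\,w^{-2}(2/\delta)^{r^2/2}.
\]
\end{lemma}

\begin{proof}
For the edge $ij$, the coefficient in \eqref{eq:series} is $(\theta_i\theta_j/(1-\theta_i\theta_j))^{1/2}(B_{\sigma_i\sigma_j}-1)$. For the sign $\xi_{ij}$, it is $\E[\xi_{ij}\mid\sigma]$. Replace $1-\theta_i\theta_j$ by $1-\theta_{\max}^2$, and append the coordinates $i=j$ with a factor $2^{-1/2}$. By \eqref{eq:spec}, the resulting vectors satisfy
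\[
|\ip\Delta{\Delta'}|=\frac12\Big|\sum_{k,l}\Big(\frac{\mu_k\mu_l|\theta|^2}{1-\theta_{\max}^2}+\zeta^2\Big)Z_{kl}^2\Big|\le\frac{1-\delta}2|Z|^2,
\qquad Z_{kl}:=\sum_i\frac{\theta_i}{|\theta|}\phi_k(\sigma_i)\phi_l(\sigma_i').
\]
This upper bound is nonnegative, so we may remove the conditioning on $\sigma$ and $\sigma'$ at the cost of a factor $w^{-2}$. Then $Z$ has identity covariance and is a sum of independent centered vectors of norm at most $\beta$.

For $|x|\le1$ we have $e^x\le1+x+x^2(1+|x|)/2$. Thus for a unit vector $y$ and $|t|\le1/\beta$,
\[
\E e^{t\ip yZ}\le\exp\big(t^2(1+\beta|t|)/2\big).
\]
Let $1\le j\le D$ and $t=\sqrt{2j}$. Using $x^{2j}\le(2j)!\cosh x$ and $j!\le e\sqrt j\,(j/e)^j$, we get
\[
\E\ip yZ^{2j}\le\frac{(2j)!}{(2j)^j}\,e^{j(1+\delta/2)}\le3\sqrt D\,e^{j\delta/2}\,\frac{(2j)!}{2^jj!}.
\]
The last fraction is the $2j$-th moment of a standard Gaussian variable. Averaging over $y$ gives $\E|Z|^{2j}\le3\sqrt De^{j\delta/2}\E|G|^{2j}$, where $G$ is standard Gaussian in dimension $(r-1)^2$.

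Finally, $(1-\delta)e^{\delta/2}\le1-\delta/2$. The series in \eqref{eq:series} is therefore at most
\[
3\sqrt D\,w^{-2}\,\E\exp\big((1-\delta/2)|G|^2/2\big)=3\sqrt D\,w^{-2}(2/\delta)^{(r-1)^2/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}\label{sec:pf2}

Take $n$ large, and set
\begin{equation}\label{eq:par}
D=\lfloor n^\gamma\rfloor,\qquad\eps=n^{-4c},\qquad\eta=e^{-n^{3c}},\qquad\zeta^2=\delta/2,\qquad\tau=n^{-2c}\sqrt{nm}.
\end{equation}
Since $43c<\gamma$, condition \eqref{eq:D} holds whenever $\log(RN)=O(n^{3c})$. This is the only way in which the size of $Q$ is used.

We have $r\le n^c$ and $\beta\le n^{c-\gamma}$. Lemma~\ref{lem:adv}, with $2D$ and $\delta/2$ in place of $D$ and $\delta$, gives
\begin{equation}\label{eq:advb}
\Adv_{2D}(P_1^+)\le\exp(O(n^{2c})).
\end{equation}
Call a quantity \emph{negligible} if it is $\exp(-\Omega(n^{3c}))$. Call an event \emph{overwhelming} if its complement has negligible probability. A negligible quantity stays negligible when multiplied by \eqref{eq:advb} or by a power of $n$. All entries of $W$ are polynomially bounded, so the rescalings needed to apply Theorem~\ref{thm:transfer} and Corollary~\ref{cor:value} are harmless.

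\paragraph{Step 1: concentration and stability.}
Let $A'$ be a $t$-resampling of $A$ with respect to $P_0$, where $t\le2\eps$. We claim that the following events are overwhelming:
\begin{align}
|v(A)-v_0|&\le\tau&&\text{under }P_0,\label{eq:conc}\\
\max_{Y\in Q}|\ip{W(A)-W(A')}{Y}|&\le C_1\tau&&\text{under both }P_0\text{ and }P_1,\label{eq:stab}
\end{align}
where $C_1$ is a constant.

By Hoeffding's inequality, the event that $|\sum_i\theta_i\phi_k(\sigma_i)|\le n^{3c}|\theta|$ for all $k$ is overwhelming, even after conditioning the labels. Fix such labels. Since $\mu_*\le1/|\theta|$ and $|\theta|\le\sqrt m$, \eqref{eq:spec} gives
\[
\sum_{i,j}\theta_i\theta_jB_{\sigma_i\sigma_j}\le m+n^{7c}\sqrt m\le2m .
\]
By a Chernoff bound, the event $\max(\|A\|_1,\|A'\|_1)\le3m$ is overwhelming in both models. Any two graphs with this property satisfy
\begin{equation}\label{eq:lip}
\|W(A)-W(A')\|_{\infty\to1}\le(1+6\lambda m)\|A-A'\|_{\infty\to1},
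\end{equation}
because $\|d-d'\|_1\le\|A-A'\|_{\infty\to1}$.

By \eqref{eq:lip} and Lemma~\ref{lem:groth}, $v$ is $O(1)$-Lipschitz in Hamming distance on $\{\|A\|_1\le3m\}$. Extend it from this set to all graphs with the same Lipschitz constant. Lemma~\ref{lem:conc}(i) bounds the probability that the extension deviates from its mean by $\tau/2$ by $\exp(-\Omega(n^{1-4c}))$. That mean differs negligibly from $v_0$, which proves \eqref{eq:conc}.

For \eqref{eq:stab}, it suffices to show that $\|A-A'\|_{\infty\to1}=O(\tau)$ on an overwhelming event. Given the labels, the entries of $A-A'$ above the diagonal are independent, and the expected number of nonzero entries is $O(\eps m)$. If $\eps m\le n$, a Chernoff bound gives $\|A-A'\|_1=O(\eps m)=O(\tau)$.

If $\eps m>n$, apply Bernstein's inequality and a union bound over the $4^n$ pairs of sign vectors. This bounds the $\infty\to1$ norm of the centered matrix by $O(\sqrt{\eps mn}+n)=O(\tau)$. The conditional mean of $A-A'$ is zero under $P_0$. Under $P_1$, its $\ell_1$ norm is at most
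\[
2\eps m\mu_*/\pi_{\min}\le2\eps n^c\sqrt{nm}=O(\tau),
\]
where we used $\mu_*\le1/|\theta|\le\sqrt{n/m}$. This proves \eqref{eq:stab}.

\paragraph{Step 2: the value does not increase.}
The map $W$ has degree two. By \eqref{eq:conc}, Corollary~\ref{cor:value} applies with $t=v_0+\tau$ and a negligible error parameter. Hence $\E_{P_1}(h_Q(T_\eps W)-v_0-\tau)_+$ is negligible. By \eqref{eq:stab} and Jensen's inequality, $\E_{P_1}|h_Q(T_\eps W)-v|=O(\tau)$. Therefore
\begin{equation}\label{eq:upper}
\E_{P_1}(v-v_0)_+=O(\tau).
\end{equation}

\paragraph{Step 3: a polynomial that is nearly feasible.}
For each graph $A$, fix an optimizer $\widehat Y(A)$. Lemma~\ref{lem:Lp}, applied entrywise, gives a function $f$ of degree $O(n^{19c})$ whose $L^4$ distance from $T_\eps\widehat Y$ is negligible. Put
\[
\widetilde Y=T_\eps f,\qquad\overline Y=T_{2\eps}\widehat Y .
\]
Then $\|\widetilde Y-\overline Y\|_{L^4}$ is negligible. So is $\|\dist(f,Q)\|_{L^4}$, because $T_\eps\widehat Y$ takes values in $Q$.

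Now draw $(\sigma,A,\xi)$ from $P_1^+$, and let $(A',\xi')$ be an $\eps$-resampling of $(A,\xi)$. Resampling does not increase the advantage, so Theorem~\ref{thm:transfer} applies to the law of $A'$ with the bound \eqref{eq:advb}. Let $Y^\circ$ be the point of $Q$ nearest to $\widetilde Y(A')$. We obtain that
\begin{equation}\label{eq:feas}
\E|Y^\circ-\widetilde Y(A')|\quad\text{is negligible.}
\end{equation}

\paragraph{Step 4: its objective value and overlap.}
Consider the map $g=(g_1,g_2)$, of degree at most $D$, given by
\[
g_1=\ip{W(A)}{\widetilde Y(A)},\qquad g_2=\sum_{i<j}\sqrt{\theta_i\theta_j}\,\xi_{ij}\widetilde Y_{ij}(A).
\]
Define $\bar g$ in the same way, with $\overline Y$ in place of $\widetilde Y$. If $A''$ is a $2\eps$-resampling of $A$, then
\[
\bar g_1=\E\big[v(A'')+\ip{W(A)-W(A'')}{\widehat Y(A'')}\ \big|\ A\big].
\]
By \eqref{eq:conc}, \eqref{eq:stab} and Markov's inequality, the event $|\bar g_1-v_0|\le(C_1+2)\tau$ is overwhelming under $P_0$. Since $|\overline Y_{ij}|\le1$, Hoeffding's inequality shows that $|\bar g_2|\le n^{2c}\sqrt m$ is overwhelming under $P_0^+$.

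These two inequalities define a rectangle in $\R^2$, which is a set of size at most four. The distance from $g$ to this rectangle has negligible $L^4$ norm. By Theorem~\ref{thm:transfer} and Jensen's inequality, the vector $\E g(A',\xi')=\E_{P_1^+}T_\eps g$ lies within negligible distance of the rectangle.

For the first coordinate, \eqref{eq:feas} and \eqref{eq:stab} now give
\begin{equation}\label{eq:lower}
\E\ip{W(A)}{Y^\circ}\ge v_0-O(\tau).
\end{equation}
For the second, $\xi'$ and $A'$ are independent given $\sigma$, so
\[
\E g_2(A',\xi')=\frac{e^{-\eps}\zeta}{|\theta|}\,\E\sum_{i<j}\theta_i\theta_j\Pi_{\sigma_i\sigma_j}\widetilde Y_{ij}(A').
\]
Note that $|\theta|/\sqrt m\le\theta_{\max}/|\theta|\le n^{-\gamma}$. Using \eqref{eq:feas} and restoring the diagonal terms, we find
\begin{equation}\label{eq:ov}
\E\Ov(Y^\circ)=O\Big(\frac{n^{2c}|\theta|}{\sqrt m}+\frac{n^c|\theta|^2}{m}\Big)=O(n^{2c-\gamma}).
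\end{equation}

\paragraph{Conclusion.}
We always have $v(A)\ge\ip{W(A)}{Y^\circ}$. Hence \eqref{eq:upper} and \eqref{eq:lower} imply
\[
\E_{P_1}|v-v_0|=O(\tau),\qquad\E\big[v(A)-\ip{W(A)}{Y^\circ}\big]=O(\tau).
\]
The random variables here and in \eqref{eq:ov} are nonnegative. Markov's inequality proves (a) and (b) under $P_1$. Part (a) under $P_0$ follows from \eqref{eq:conc}.\qed

\subsection{Proof of Theorem~\ref{thm:exact}}

Intersect $Q$ with $\{Y\succeq0,\ Y_{ii}\le1\}$. This keeps every partition matrix in $Q$ and adds $O(n)$ to the size, so the proof of Theorem~\ref{thm:approx} applies to the new set. We compare the model with one whose signal is slightly stronger.

Define $\mu'>\mu$ by $\mu'^2|\theta|^2=(1-\delta/2)(1-\theta_{\max}^2)$. Replacing $\mu$ by $\mu'$ in \eqref{eq:sym} gives a valid model. Indeed, $\mu'\le1/|\theta|\le1$ and $\theta_{\max}^2(1+r\mu')\le1-\delta+n^{c-\gamma}\le1$. Moreover,
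\begin{equation}\label{eq:gap}
\mu'-\mu\ge\frac{\delta^{3/2}}{4|\theta|}\ge\frac{\delta^2}4\sqrt{\frac nm}.
\end{equation}

Draw $A$ and $A'$ from the two models with the same labels. Let $e_{ab}$ and $e'_{ab}$ be the sums of their entries over the block of communities $(a,b)$, and let $G_a=\sum_{i:\sigma_i=a}\theta_i$. By the inequalities of Hoeffding and Bernstein, the following hold on an overwhelming event. First, $|G_a-\sqrt m/r|\le n^{3c}|\theta|$ for all $a$. Second, for all $a$ and $b$,
\begin{align*}
e'_{ab}-e_{ab}&=(\mu'-\mu)(r\ind{a=b}-1)G_aG_b+O(n^{3c}\sqrt m)\\
&=(\mu'-\mu)(r\ind{a=b}-1)\frac m{r^2}+O(n^{4c}\sqrt m).
\end{align*}
Summing over $b$ shows that the total degree of each community differs between the two graphs by $O(n^{5c}\sqrt m)$. Since both degree sums are at most $3m$, the penalty $\lambda d^\top Y^*d$ also differs by $O(n^{5c}\sqrt m)$. Summing over $a=b$ and using \eqref{eq:gap}, we get
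\[
\ip{W(A')-W(A)}{Y^*}=(\mu'-\mu)\Big(1-\frac1r\Big)m+O(n^{5c}\sqrt m)\ge\frac{\delta^2}9\sqrt{nm}.
\]
The two models have the same null model, and hence the same $v_0$. Apply Theorem~\ref{thm:approx}(a) to both, with $\delta/2$ in place of $\delta$. With probability $1-O(n^{-c})$,
\[
v(A)\ge v(A')-2n^{-c}\sqrt{nm}\ge\ip{W(A')}{Y^*}-2n^{-c}\sqrt{nm}\ge\ip{W(A)}{Y^*}+\frac{\delta^2}{10}\sqrt{nm}.\qed
\]

\subsection{Proof of Theorem~\ref{thm:hidden}}

Intersect $Q$ with $\{Y\succeq0,\ 0\le Y\le J,\ \Tr Y=K,\ \ip JY=K^2\}$. This adds $O(n^2)$ to the size, and it suffices to find a better point than $\mathbf 1_S\mathbf 1_S^\top$ in the smaller set. On that set, $\ip AY$ differs by a constant from $\ip{f(A)}Y$, where $f(A)=A-q(J-I)$. Put
\[
v(A)=h_Q(f(A)),\qquad V=K\sqrt{nq(1-q)}\ge Kn^{\gamma/2}/2 .
\]
Let $\nu$ be the law of the Erd\H{o}s--R\'enyi graph with edge probability $q$, and let $v_0$ be a median of $v$ under $\nu$. Since $|Y|\le K$ on $Q$, the function $v$ is convex and $\sqrt2K$-Lipschitz in the edge variables. Lemma~\ref{lem:conc}(ii) gives
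\begin{equation}\label{eq:tal}
\nu\{|v-v_0|>Kn^{2c}\}\le4\exp(-n^{4c}/8).
\end{equation}

We bound $v_0$ from below using an auxiliary DCSBM. Take $\theta_i=\sqrt q$, $\pi=(K/n,1-K/n)$ and
\[
B_{ab}=1+\mu\phi_1(a)\phi_1(b),\qquad\mu=\sqrt{(1-\delta/2)(1-q)/(nq)} .
\]
This is a valid model for large $n$, since $\mu\le1$ and $qB_{ab}\le q+\sqrt{nq}/K\le1$. Condition the first community $U$ to have size $K$, so that $w\ge1/(n+1)$, and call the resulting law $P$. It has $\kappa=1-\delta/2$ and $\beta=\sqrt n/K\le n^{-\gamma}$.

Take $D,\eps,\eta$ as in \eqref{eq:par}. Lemma~\ref{lem:adv} with $\zeta=0$ shows that $\Adv_{2D}(P)$ is polynomially bounded. Also,
\[
\E_Pv\ge\E_P\ip{f(A)}{\mathbf 1_U\mathbf 1_U^\top}=K(K-1)q\mu\,\frac{n-K}K=\big(\sqrt{1-\delta/2}-o(1)\big)V .
\]
Since $T_\eps f=e^{-\eps}f$, Corollary~\ref{cor:value} and \eqref{eq:tal} give $e^{-\eps}\E_Pv\le v_0+Kn^{2c}+o(1)$. By \eqref{eq:tal} again, $v\ge(\sqrt{1-\delta/2}-o(1))V$ with high probability under $\nu$.

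The hidden community model is obtained from $\nu$ by adding edges. This cannot decrease $v$, because $Y\ge0$ on $Q$. On the other hand, Chebyshev's inequality shows that with high probability
\[
\ip{f(A)}{\mathbf 1_S\mathbf 1_S^\top}\le K^2(p-q)+K\log n\le\big(\sqrt{1-\delta}+o(1)\big)V .
\]
Hence $\mathbf 1_S\mathbf 1_S^\top$ is not a maximizer.\qed

\appendix
\section{Supporting lemmas}

We record the standard results used above.

\begin{lemma}[Semidefinite duality under Slater's condition]\label{lem:dual}
Suppose that the affine space $\cL$ contains a positive definite matrix. An affine function $\psi$ is nonnegative on $\PSD^R\cap\cL$ if and only if there are $H\succeq0$ and $u\ge0$ such that $\psi(X)=\ip HX+u$ for all $X\in\cL$.
\end{lemma}

\begin{lemma}[Stein {\cite[Chapter III]{Stein}}]\label{lem:stein}
A self-adjoint Markov semigroup $e^{-t\cN}$ satisfies $\|e^{-z\cN}\|_{L^p\to L^p}\le1$ for $1<p<\infty$ and $|\arg z|<\frac\pi2(1-|2/p-1|)$. On a finite space, the bound extends by continuity to the closed sector. For $p=8$, this sector is $|\arg z|\le\pi/8$.
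\end{lemma}

\begin{lemma}[Grothendieck's inequality; see \cite{GV}]\label{lem:groth}
If $Y\succeq0$ and $Y_{ii}\le1$ for all $i$, then $|\ip XY|\le2\|X\|_{\infty\to1}$ for every matrix $X$.
\end{lemma}

\begin{lemma}\label{lem:conc}
Let $x_1,x_2,\dots$ be finitely many independent random variables.
\begin{enumerate}
\item[(i)] Suppose that $\sum_e\Pr(x_e\ne0)\le m$, and that changing one variable changes $\psi$ by at most $b$. Then
\[
\Pr(|\psi-\E\psi|>t)\le2\exp\Big(-\frac{t^2}{2(b^2m+bt)}\Big).
\]
\item[(ii)] Suppose that $x_e\in[0,1]$, and that $\psi$ is convex and $b$-Lipschitz in the Euclidean norm. Then
$\Pr(|\psi-\operatorname{median}(\psi)|>t)\le4\exp(-t^2/(4b^2))$.
\end{enumerate}
\end{lemma}

Part (i) is Freedman's inequality \cite{Fr} for the Doob martingale of $\psi$, whose increment at $e$ has conditional variance at most $b^2\Pr(x_e\ne0)$. Part (ii) is Talagrand's inequality \cite{Ta}.

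\end{document}
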